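\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{bbm}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ind}{\mathbbm{1}}
\newcommand{\sgn}{\operatorname{sgn}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{deff}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[The small ball inequality up to a logarithm]{The small ball inequality for multiparameter dyadic martingales, up to a logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The small ball conjecture asserts that, for $d$-parameter Haar sums over boxes of volume $2^{-n}$, the lower bound for the supremum norm given by the square function can be improved by the factor $n^{1/2}$. This is known for $d=2$, and for $d\geq3$ with a small power of $n$. We prove it in every dimension up to a power of $\log n$. Consequently, any $N$ points in $[0,1)^d$ have star discrepancy at least $(\log N)^{d/2-o(1)}$, and the logarithmic exponent in the small ball problem for the Brownian sheet equals $2d-1$. The proof replaces Riesz products by martingales with prescribed conditional cumulants.
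\end{abstract}

\maketitle

\section{Introduction}
We begin with notation and with what is known about lower bounds for the maximal function of a multiparameter martingale. A fuller account of the small ball problem is given in \cite{BLV}.

Fix $d\geq2$, put $[d]=\{1,\ldots,d\}$ and equip $\Omega=[0,1)^d$ with Lebesgue measure. Implied constants depend only on $d$ unless we say otherwise. The set $\N^d$, where $0\in\N$, is ordered coordinatewise. We write $|q|=q_1+\cdots+q_d$ and $\mathbf 1=e_1+\cdots+e_d$, and $q[l,u]$ is the point $q$ with its $l$-th coordinate replaced by $u$.

The Haar function $h_J$ of a dyadic interval $J$ is $-1$ on its left half and $1$ on its right half. For a dyadic box $R=J_1\times\cdots\times J_d$ we put $h_R=h_{J_1}\otimes\cdots\otimes h_{J_d}$. The Rademacher functions and their products are
\[
r_{l,s}(x)=\sum_{|J|=2^{-s}}h_J(x_l),\qquad r_{q,A}=\prod_{l\in A}r_{l,q_l},\qquad r_q=r_{q,[d]}.
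\]
The $\sigma$-algebras $\F_q=\sigma(r_{l,s}:l\in[d],\ s<q_l)$ form the $d$-parameter dyadic filtration. With $\E_q=\E(\,\cdot\mid\F_q)$, the martingale differences, the square function and the maximal function are
\[
\Delta_qf=r_q\,\E_q(fr_q),\qquad Sf=\Big(\sum_q|\Delta_qf|^2\Big)^{1/2},\qquad Mf=\sup_q|\E_qf|.
\]
We measure the $n$-th layer of a real function $f$ by
\[
\Lambda_n(f)=\sum_{|q|=n}\|\Delta_qf\|_1=\sum_{|R|=2^{-n}}|\langle f,h_R\rangle|.
\]

On regular filtrations such as this one, $\|Sf\|_p\lesssim_p\|Mf\|_p$ for all finite $p$, see \cite{brossard,rey}. Rzeszut \cite{Rz1,Rz2} studies the comparison of $S$ and $M$ at $p=1$ without regularity. We are concerned with the other endpoint, where $\|Mf\|_\infty=\|f\|_\infty$ and the square function no longer gives the right lower bound. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:trivial}
\Lambda_n(f)\lesssim n^{\frac{d-1}2}\|Sf\|_1\leq n^{\frac{d-1}2}\|f\|_\infty .
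\end{equation}
The \emph{small ball conjecture} states that
\begin{equation}\label{eq:conj}
2^{-n}\sum_{|R|=2^{-n}}|\alpha_R|\lesssim n^{\frac{d-2}2}\Big\|\sum_{|R|\geq2^{-n}}\alpha_Rh_R\Big\|_\infty .
\end{equation}
Random signs on the boxes of volume $2^{-n}$ show that the exponent cannot be lowered.

In two parameters \eqref{eq:conj} is a theorem of Talagrand \cite{talagrand}. It has a short proof by Riesz products, a method due to Hal\'asz \cite{halasz} and Temlyakov \cite{temlyakov}.

For $d\geq3$, the best earlier bounds known to us improve the exponent in \eqref{eq:trivial} by a small $\eta_d>0$ in place of $\frac12$. They are due to Bilyk and Lacey \cite{BL} and Bilyk, Lacey and Vagharshakyan \cite{BLV}, who build on the work of Beck \cite{beck}. For $d=3$ and coefficients $\pm1$, the gain $\frac18$ is obtained in \cite{BLPV}.

Two classical problems have followed the same course. The first concerns the discrepancy function of a set $\mathcal P\subset\Omega$ of $N$ points,
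\[
D_{\mathcal P}(x)=\#\big(\mathcal P\cap[0,x)\big)-Nx_1\cdots x_d .
\]
Roth \cite{roth} proved $\|D_{\mathcal P}\|_\infty\gtrsim(\log N)^{(d-1)/2}$. The exponent was raised by $\frac12$ for $d=2$ by Schmidt \cite{schmidt}, and by $\eta_d$ for $d\geq3$ in \cite{BL,BLV}. The second concerns the Brownian sheet $\mathbb B$ on $\Omega$. It is known \cite{DKLL} that
\begin{equation}\label{eq:dkll}
-\log\PP(\|\mathbb B\|_\infty\leq\delta)\lesssim\delta^{-2}\big(\log\tfrac1\delta\big)^{2d-1},
\end{equation}
and that this is sharp for $d=2$ \cite{talagrand}.

We are going to prove \eqref{eq:conj} for every $d\geq3$ with an additional factor $(\log n)^{8d}$ on the right hand side (Theorem \ref{thm:main}). This determines the sharp power of $n$, although it falls short of the conjecture itself. We deduce that
\begin{align}
\|D_{\mathcal P}\|_\infty&\gtrsim\frac{(\log N)^{d/2}}{(\log\log N)^{8d}},\label{eq:disc}\\
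-\log\PP(\|\mathbb B\|_\infty\leq\delta)&\gtrsim\frac{\delta^{-2}(\log\frac1\delta)^{2d-1}}{(\log\log\frac1\delta)^{16d}}\label{eq:sheet}
\end{align}
for large $N$ and small $\delta$.

The proof is by duality. We choose the Haar coefficients of a test function $\Psi$ one at a time, so that under $\Psi\,dx$ the joint conditional cumulant of the next $d$ signs takes a prescribed value. The coefficients with $|q|\leq n$ are then exactly those we need, and the difficulty is to show that $\Psi$ is essentially a probability density. The lower cumulants are sums against signs centered at many different points of $\N^d$. We split each such sum into $d$ one-parameter martingales, one for each marginal filtration, and estimate them by a matrix martingale inequality. Passing to the marginal filtrations is in the spirit of the Davis--Garsia decomposition of \cite{Rz1}, but no result of that paper is used.

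\section{Matrix martingales and flattening norms}
Our probabilistic tool is the matrix Freedman inequality \cite[Corollary 1.3]{tropp}. All matrix norms are operator norms.

\begin{thm}[Tropp]\label{thm:tropp}
Let $(Y_s)$ be a finite sequence of random complex $m_1\times m_2$ matrices and $(\mathcal G_s)$ a filtration. Suppose that $Y_s$ is $\mathcal G_{s+1}$-measurable, $\E(Y_s\mid\mathcal G_s)=0$ and $\|Y_s\|\leq b$. Let $V$ be the larger of the norms of $\sum_s\E(Y_sY_s^*\mid\mathcal G_s)$ and $\sum_s\E(Y_s^*Y_s\mid\mathcal G_s)$. Then, for $t,v>0$,
\[
\PP\Big(\Big\|\sum_sY_s\Big\|\geq t,\ V\leq v\Big)\leq(m_1+m_2)\exp\Big(-\frac{t^2/2}{v+bt/3}\Big).
\]
\end{thm}

From now on $n$ is large in terms of $d$, and
\[
L=\log n,\qquad I=\{0,1,\ldots,n+1\}.
\]
A \emph{tensor} is a function $T:I^A\to\mathbb C$, where $A$ is a finite nonempty set of variables. Each splitting of $A$ into two nonempty sets turns $T$ into a matrix, called a \emph{flattening}. If $|A|\geq2$, let $\|T\|_*$ be the largest norm of a flattening. If $|A|=1$, let $\|T\|_*=\max|T|$. Such norms appear whenever matrix inequalities are iterated, as in \cite{HP}. We need tensors that depend on further variables.

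\begin{deff}
An \emph{array} is a function $F$ of finitely many variables ranging over $I$. Let $A$ be a nonempty set of these variables, called \emph{legs}; the others are called \emph{parameters}. Identify $I$ with $\Z/|I|\Z$ and write $F=\sum_\chi F_\chi\,\chi$, where $\chi$ runs over the characters in the parameters and the $F_\chi$ are tensors on $I^A$. We put
\[
\|F\|_A=\sum_\chi\|F_\chi\|_* .
\]
For arrays on $I^d$, the variable $q_l$ is referred to as $l$.
\end{deff}

\begin{lem}\label{lem:calc}
\textup{(i)} We have $\max|F|\leq\|F\|_A$. The norm is unchanged by adding a parameter on which $F$ does not depend. It is not increased by fixing the value of a parameter or, if $|A|\geq2$, of a leg.

\textup{(ii)} If $A_1\cap A_2=\{u\}$, then $\|F_1F_2\|_{A_1\cup A_2}\leq\|F_1\|_{A_1}\|F_2\|_{A_2}$. In particular, $\|\cdot\|_{\{u\}}$ is a Banach algebra norm.

\textup{(iii)} If in addition $|A_1|,|A_2|\geq2$, then
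\[
\Big\|\sum_{u\in I}F_1F_2\Big\|_{(A_1\cup A_2)\setminus\{u\}}\leq\|F_1\|_{A_1}\|F_2\|_{A_2}.
\]

\textup{(iv)} If $u,v$ are distinct variables and each $P(u)\subset I$ is an interval, then $\|\ind_{\{v\in P(u)\}}\|_{\{u\}}\lesssim L$. For fixed $t\in I$ we have $\|\ind_{\{v=t\}}\|_{\{u\}}=1$.
\end{lem}

In (ii) and (iii), a parameter of one factor may be a leg of the other.

\begin{proof}
Part (i) holds because passing to a submatrix does not increase the norm.

Multiplying a tensor by a unimodular function of one leg does not change $\|\cdot\|_*$. After expanding both factors into characters, it is therefore enough to prove (ii) and (iii) for tensors $T_1$ on $I^{A_1}$ and $T_2$ on $I^{A_2}$.

In (ii) the case $A_1=A_2=\{u\}$ is clear. Otherwise consider a flattening of $T_1T_2$; by transposition we may assume that $u$ is a row variable. If both $A_1$ and $A_2$ contain column variables, the matrix is a submatrix of the tensor product of a flattening of $T_1$ and a flattening of $T_2$. If, say, $A_2$ contains none, the norm is at most
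\[
\|T_1\|_*\max_u\|T_2(u,\cdot)\|_{\ell_2}\leq\|T_1\|_*\|T_2\|_* .
\]

In (iii) let $C$ and $C'$ be the sets of row and column variables. The sets $C$, $C'$, $A_1\setminus\{u\}$ and $A_2\setminus\{u\}$ are nonempty, so after a transposition we may assume that $A_1\cap C$ and $A_2\cap C'$ are nonempty. Flatten $T_1$ with rows $A_1\cap C$, and $T_2$ with columns $A_2\cap C'$. The matrix to be estimated is then $(T_1\otimes\mathrm{Id})(\mathrm{Id}\otimes T_2)$.

For (iv), the Fourier coefficient of the indicator of an interval at a frequency $0<|\theta|\leq|I|/2$ has modulus at most $1/(2|\theta|)$, whatever the interval. For a single point, all coefficients have modulus $1/|I|$.
\end{proof}

\begin{lem}\label{lem:khin}
Let $\Q$ be a probability measure and $(\mathcal G_s)$ a filtration. For $s\in I$, let $\zeta_s$ be $\mathcal G_{s+1}$-measurable with $|\zeta_s|\leq2$ and $\E_\Q(\zeta_s\mid\mathcal G_s)=0$. Let $W(q,s)$ be a random array on $I^d\times I$ such that $W(\cdot,s)$ is $\mathcal G_s$-measurable, and let $\emptyset\neq A\subset[d]$. Then, with $\Q$-probability at least $1-n^{-3d}$, either $\|W\|_{A\cup\{s\}}>2^{n^2}$ or
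\[
\Big\|\sum_sW(\cdot,s)\zeta_s\Big\|_A\lesssim L\big(\|W\|_{A\cup\{s\}}+n^{-1}\big).
\]
\end{lem}

\begin{proof}
Fix a character $\chi$ and a splitting of $A$, and let $W_s$ be the corresponding flattening of $W_\chi(\cdot,s)$. If $|A|=1$, let $W_s$ be the diagonal matrix with entries $W_\chi(\cdot,s)$. Regarding $s$ as a column or as a row variable, we see that
\[
\Big\|\sum_sW_sW_s^*\Big\|\leq\|W_\chi\|_*^2,\qquad\Big\|\sum_sW_s^*W_s\Big\|\leq\|W_\chi\|_*^2 .
\]
In particular $\|W_s\|\leq\|W_\chi\|_*$. For $\sigma>0$ apply Theorem \ref{thm:tropp} to $Y_s=\zeta_sW_s\ind_{\{\|W_s\|\leq\sigma\}}$, with $b=2\sigma$ and $v=4\sigma^2$. For $\beta\geq12$ it gives
\[
\Q\Big(\|W_\chi\|_*\leq\sigma,\ \Big\|\sum_sW_s\zeta_s\Big\|\geq\beta L\sigma\Big)\leq2|I|^dn^{-\beta/2}.
\]
Take the union over all $\chi$, all splittings and all $\sigma=2^i|I|^{-d-1}$ with $0\leq i\leq2n^2$. If $\beta$ is large in terms of $d$, its probability is at most $n^{-3d}$. Outside this union, and if $\|W\|_{A\cup\{s\}}\leq2^{n^2}$, use for each $\chi$ the least such $\sigma\geq\|W_\chi\|_*$. It is at most $2\|W_\chi\|_*+|I|^{-d-1}$, and it remains to sum over $\chi$.
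\end{proof}

\section{Main lemma}
Consider a Haar polynomial and its martingale,
\[
\Psi=1+\sum_{q\in I^d}c_qr_q,\qquad\Psi_p=\E_p\Psi=1+\sum_{q+\mathbf 1\leq p}c_qr_q,
\]
where each $c_q$ is real and $\F_q$-measurable. On the set $\{\Psi_q\neq0\}$ we define the conditional moments and cumulants by
\[
\mu_A(q)=\frac{\E_q(\Psi r_{q,A})}{\Psi_q},\qquad
\sum_{\emptyset\neq A\subset[d]}\kappa_A(q)z^A=\log\sum_{A\subset[d]}\mu_A(q)z^A .
\]
Here $z^A=\prod_{l\in A}z_l$, and the logarithm is a finite sum in the algebra $\R[z_1,\ldots,z_d]/(z_1^2,\ldots,z_d^2)$. On $\{\Psi_q=0\}$ we put $\kappa_A(q)=0$. Each $\kappa_A(q)$ is $\F_q$-measurable. Since $\Psi_p=1$ whenever $p$ has a zero coordinate,
\begin{equation}\label{eq:face}
\kappa_A(q)=0\quad\text{if }q_l=0\text{ for some }l\notin A.
\end{equation}

We have $\Psi_q\mu_{[d]}(q)=c_q$. On the other hand, $\Psi_q$ and the moments $\mu_A(q)$ with $A\neq[d]$ involve only the $c_{q'}$ with $q'\leq q$, $q'\neq q$. Moreover, $\kappa_{[d]}-\mu_{[d]}$ is a fixed linear combination of products of at least two moments $\mu_A$ with $\emptyset\neq A\neq[d]$. Hence the following definition makes sense.

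\begin{deff}\label{def:gen}
Let $T(q)$, $q\in I^d$, be real $\F_q$-measurable functions. The martingale \emph{generated by} $T$ is obtained by choosing $c_q$, by induction on $|q|$, so that $\kappa_{[d]}(q)=T(q)$ on $\{\Psi_q\neq0\}$ and $c_q=0$ on $\{\Psi_q=0\}$.
\end{deff}

For $d=2$ this is a version of the vine construction of joint distributions \cite{vines}. If also $T$ is small and supported on one layer, it gives the usual Riesz product. The next lemma describes how the cumulants change when one sign is revealed. Similar hierarchies occur in stochastic localization \cite{eldan}.

\begin{lem}\label{lem:update}
If $\Psi_q\neq0$, then $\Psi_{q+e_l}=\Psi_q\big(1+\kappa_{\{l\}}(q)r_{l,q_l}\big)$. If also $\Psi_{q+e_l}\neq0$, then for nonempty $A\not\ni l$
\begin{equation}\label{eq:update}
\kappa_A(q+e_l)-\kappa_A(q)=\sum_\pi\gamma_\pi\,\eta_l(q)^{|\pi|}\prod_{B\in\pi}\kappa_{B\cup\{l\}}(q).
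\end{equation}
Here $\pi$ runs over the partitions of $A$, $\gamma_\pi=(-1)^{|\pi|-1}(|\pi|-1)!$, and
\[
\eta_l(q)=\frac{r_{l,q_l}}{1+\kappa_{\{l\}}(q)r_{l,q_l}}=\frac{r_{l,q_l}-\kappa_{\{l\}}(q)}{1-\kappa_{\{l\}}(q)^2},
\]
the second expression being valid when $|\kappa_{\{l\}}(q)|\neq1$.
\end{lem}

\begin{proof}
Put $r=r_{l,q_l}$. The expansion $\Psi_{q+\mathbf 1}=\Psi_q\sum_A\mu_A(q)r_{q,A}$ gives the first claim, and also
\[
\mu_A(q+e_l)=\frac{\mu_A(q)+r\mu_{A\cup\{l\}}(q)}{1+r\kappa_{\{l\}}(q)}\qquad(l\notin A).
\]
Let $U=\sum\kappa_B(q)z^B$ and $U'=\sum\kappa_{B\cup\{l\}}(q)z^B$, with both sums over nonempty $B\not\ni l$. Since $z_l^2=0$,
\[
\sum_A\mu_A(q)z^A=e^U\big(1+z_l(\kappa_{\{l\}}(q)+U')\big).
\]
It follows that $\sum_{A\not\ni l}\mu_A(q+e_l)z^A=e^U(1+\eta_l(q)U')$. Take logarithms and compare the coefficients of $z^A$.
\end{proof}

Let $a_l(q)=\kappa_{\{l\}}(q)$ if $|\kappa_{\{l\}}(q)|\leq\frac14$, and $a_l(q)=0$ otherwise. For a lattice path $\Gamma$ from $0$ to $p$ with steps $q\to q+e_l$, put
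\begin{equation}\label{eq:path}
Z_\Gamma=\prod_{\text{steps of }\Gamma}\big(1+a_l(q)r_{l,q_l}\big).
\end{equation}
The partial products form a positive martingale along $\Gamma$, so $Z_\Gamma$ is a probability density. By Lemma \ref{lem:update}, $Z_\Gamma=\Psi_p$ wherever $|\kappa_{\{l\}}(q)|\leq\frac14$ holds at every step. We write $\bar p=(n+1,\ldots,n+1)$.

\begin{lem}\label{lem:main}
Suppose that, at every point of $\Omega$, the tensor $(T(q))_{q\in I^d}$ satisfies $\|T\|_*\leq L^{-8d}$. Let $\Psi$ be generated by $T$. Then there is an event $\Omega'\in\F_{\bar p}$ on which $|\kappa_{\{l\}}(q)|\leq\frac14$ for all $l\in[d]$ and $q\in I^d$, and such that
\[
\E\Psi_{\bar p}\ind_{\Omega'}\geq1-n^{-2d}.
\]
\end{lem}

\begin{proof}
Put $\varepsilon=L^{-4d}$. For $t\in I$ let $p^t=\bar p[d,t]$, and define random arrays on $I^d$ by
\[
K^t_A(q)=\kappa_A(q)\ind_{\{q_d\leq t\}},\qquad K_A^{-1}=0 .
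\]
Let $\Omega_{-1}=\Omega$ and
\[
\Omega_t=\Omega_{t-1}\cap\big\{\|K_A^t\|_A\leq\varepsilon\text{ for all nonempty }A\subset[d]\big\}\in\F_{p^t}.
\]
We will show that
\begin{equation}\label{eq:goal}
\E\Psi_{p^t}\ind_{\Omega_{t-1}\setminus\Omega_t}\leq d2^dn^{-3d}\qquad(t\in I).
\end{equation}
We have $\Psi_{p^0}=1$, and $\E\Psi_{p^t}\ind_{\Omega_{t-1}}=\E\Psi_{p^{t-1}}\ind_{\Omega_{t-1}}$ for $t\geq1$. So summing \eqref{eq:goal} proves the lemma with $\Omega'=\Omega_{n+1}$.

Fix $t$, and write $p=p^t$ and $D_l=\{q\in I^d:q+e_l\leq p\}$. Below, definitions and statements about measurability refer to all of $\Omega$. Identities and estimates are asserted only on $\Omega_{t-1}$.

\smallskip
\emph{Step 1: the cumulants that are already small.}
We have $|\kappa_{\{d\}}(q)|\leq\varepsilon$ for $q_d<t$. Hence $\Psi_q>0$ for all $q\leq p$. Therefore \eqref{eq:update} holds for all $q\in D_l$, and $\kappa_{[d]}(q)=T(q)$ for $q\leq p$. Put
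\[
\bar K_A=K_A^{t-1}\ \text{ if }d\in A,\qquad\bar K_A=K_A^t\ \text{ if }d\notin A,
\]
and, on $\Omega_{t-1}$,
\[
\bar\eta_l=r_{l,q_l}\big(1+r_{l,q_l}\bar K_{\{l\}}\big)^{-1},\qquad\bar w_l=\big(1-\bar K_{\{l\}}^2\big)^{-1}.
\]
We claim that
\begin{equation}\label{eq:old}
\|\bar K_A\|_A\lesssim\varepsilon,\qquad\|\bar\eta_l\|_{\{l\}}\leq2,\qquad\|\bar w_l\|_{\{l\}}\leq2 .
\end{equation}
The last two bounds follow from the first one for $A=\{l\}$, by summing geometric series in a Banach algebra. The first one holds by definition if $d\in A$, so the bound for $\bar\eta_d$ is available. If $d\notin A$ and $t=0$, then $\bar K_A=0$ by \eqref{eq:face}. If $d\notin A$ and $t\geq1$, then by \eqref{eq:update}
\[
K_A^t(q)=K_A^{t-1}(q)+\ind_{\{q_d=t\}}\Big(K_A^{t-1}+\sum_\pi\gamma_\pi\bar\eta_d^{|\pi|}\prod_{B\in\pi}K^{t-1}_{B\cup\{d\}}\Big)\big(q[d,t-1]\big),
\]
and parts (i), (ii) and (iv) of Lemma \ref{lem:calc} give \eqref{eq:old}.

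Put $w_l=(1-a_l^2)^{-1}$. By \eqref{eq:old},
\[
a_l=\kappa_{\{l\}}=\bar K_{\{l\}},\qquad\eta_l=\bar\eta_l,\qquad w_l=\bar w_l\qquad\text{on }D_l,
\]
and $\kappa_{\{l,j\}}=\bar K_{\{l,j\}}$ on $D_l\cap D_j$. We will also use the following observation.
\begin{itemize}
\item[($*$)] If $q\in D_l$, then in each product in \eqref{eq:update} all but at most one of the factors $\kappa_{B\cup\{l\}}(q)$ equal $\bar K_{B\cup\{l\}}(q)$.
\end{itemize}
Indeed, if $l=d$ then $q_d<t$, and if $l\neq d$ then at most one block $B$ contains $d$.

In particular, \eqref{eq:face}, \eqref{eq:update} and induction on $|q|$ show that $|\kappa_A(q)|\leq C_d^{|q|}$ for all $A$ and all $q\leq p$. This gives the crude bound
\begin{equation}\label{eq:crude}
X:=\max_A\|K_A^t\|_A\leq e^{O(n)}.
\end{equation}

\smallskip
\emph{Step 2: passing to the marginal filtrations.}
Define the centered signs
\[
y_l(q)=\ind_{D_l}(q)\big(r_{l,q_l}-a_l(q)\big),\qquad\zeta_{k,s}=y_k\big(p[k,s]\big).
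\]
Thus $\eta_l=w_ly_l$ on $D_l$, and $\zeta_{k,s}=0$ for $s\geq p_k$. We will construct random arrays $G_{lk}(q,s)$ with three properties.
\begin{itemize}
\item[(a)] Everywhere on $\Omega$, $G_{lk}(q,s)$ vanishes unless $q\in D_l$ and $q_k\leq s<p_k$, and it is $\F_{p[k,s]}$-measurable.
\item[(b)] $\|G_{lk}\|_{\{l,s\}}\lesssim L$.
\item[(c)] $y_l(q)=\sum_{k\in[d]}\sum_{s\in I}G_{lk}(q,s)\zeta_{k,s}$.
\end{itemize}

For $j\neq l$ put $b_{lj}=w_j\kappa_{\{l,j\}}$. Formula \eqref{eq:update}, for the set $\{l\}$ and the direction $j$, reads
\begin{equation}\label{eq:onestep}
y_l(q)=y_l(q+e_j)+b_{lj}(q)y_j(q)\qquad(q\in D_l\cap D_j).
\end{equation}
Move from $q\in D_l$ to $p[l,q_l]$ by raising the coordinates $j\neq l$ one after another, in increasing order of $j$. The steps in direction $j$ start at points $q^{l,j,u}$, where $q_j\leq u<p_j$. The $i$-th coordinate of $q^{l,j,u}$ is $u$ if $i=j$, it is $p_i$ if $i<j$ and $i\neq l$, and it is $q_i$ otherwise. These points belong to $D_l\cap D_j$ and dominate $q$. Summing \eqref{eq:onestep} along the way, we get
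\[
y=y^0+\mathcal Ly,
\]
where $y_l^0(q)=\ind_{D_l}(q)\zeta_{l,q_l}$ and, for a $d$-tuple of arrays $g=(g_l)$,
\[
(\mathcal Lg)_l(q)=\ind_{D_l}(q)\sum_{j\neq l}\ \sum_{q_j\leq u<p_j}b_{lj}(q^{l,j,u})\,g_j(q^{l,j,u}).
\]

Let $\mathcal L$ act in the variable $q$ on tuples $(g_l(q,s))$, normed by $\max_l\|g_l\|_{\{l,s\}}$. In the $j$-th term we may replace $b_{lj}$ by $\bar w_j\bar K_{\{l,j\}}$. After some parameters are fixed, this is an array with legs $\{l,u\}$ and norm $\lesssim\varepsilon$, while $g_j$ has legs $\{u,s\}$. The restrictions $q_l<p_l$ and $u<p_j$ do not increase the norm. The restrictions $q_j\leq u$ and $q_d\leq t$ cost a factor $O(L)$ each. By Lemma \ref{lem:calc},
\[
\|\mathcal L\|\lesssim L^2\varepsilon,\qquad\text{so}\qquad\|\mathcal L\|\leq\tfrac12 .
\]

For each $k$ define
\[
G^0_{lk}(q,s)=\ind_{\{l=k\}}\ind_{\{q_l=s\}}\ind_{D_l}(q),\qquad(G_{lk})_l=\sum_{i\geq0}\mathcal L^i\big((G^0_{lk})_l\big),
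\]
where an entry is set equal to $0$ wherever its series diverges. Since $\|G^0_{lk}\|_{\{l,s\}}\lesssim L$, we get (b). Applying $\|\mathcal L\|\leq\frac12$ to the tuple $(y_l(q)\ind_{\{s=0\}})$ shows that $\mathcal L^iy\to0$. Hence $y=\sum_i\mathcal L^iy^0$, which is (c).

Property (a) is clear for $G^0$, and it is preserved by $\mathcal L$. Indeed, only the points $q'=q^{l,j,u}$ with $q'_k\leq s<p_k$ contribute. For them $q\leq q'\leq p[k,s]$, so $q_k\leq s$ and $b_{lj}(q')$ is $\F_{p[k,s]}$-measurable.

\smallskip
\emph{Step 3: estimating all cumulants.}
For each nonempty $A\neq[d]$ fix some $l\notin A$. By \eqref{eq:face} and \eqref{eq:update},
\begin{equation}\label{eq:integrated}
K_A^t(q)=\sum_\pi\gamma_\pi\ind_{\{q_d\leq t\}}\sum_{u<q_l}\Big(\eta_l^{|\pi|}\prod_{B\in\pi}K^t_{B\cup\{l\}}\Big)\big(q[l,u]\big).
\end{equation}
All points $q[l,u]$ occurring here lie in $D_l$.

Consider a partition with $|\pi|\geq2$. Replace $\eta_l$ by $\bar\eta_l$ and, using ($*$), replace all factors $K^t$ but one by $\bar K$. The factor belonging to $B$ has legs $B\cup\{u\}$, and any two such sets meet only in $u$. Use Lemma \ref{lem:calc}(ii) to multiply together the two indicators, the power of $\bar\eta_l$ and all these factors except the last. Then use Lemma \ref{lem:calc}(iii) to multiply by the last factor and sum over $u$. The resulting term has $\|\cdot\|_A$-norm $\lesssim L^2\varepsilon X$.

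By (c), the term with $|\pi|=1$ equals $\sum_k\sum_sW_{A,k}(q,s)\zeta_{k,s}$, where
\[
W_{A,k}(q,s)=\ind_{\{q_d\leq t\}}\sum_{u<q_l}\big(w_lK^t_{A\cup\{l\}}\big)\big(q[l,u]\big)\,G_{lk}\big(q[l,u],s\big).
\]
By (a), only the points $q[l,u]\leq p[k,s]$ contribute, so $W_{A,k}(\cdot,s)$ is $\F_{p[k,s]}$-measurable. By (b), \eqref{eq:old} and Lemma \ref{lem:calc},
\begin{equation}\label{eq:W}
\|W_{A,k}\|_{A\cup\{s\}}\lesssim L^3\|K^t_{A\cup\{l\}}\|_{A\cup\{l\}}.
\end{equation}
In view of \eqref{eq:crude}, this norm is less than $2^{n^2}$.

Let $\Q_k$ be the probability measure with density
\[
\prod_{s<p_k}\big(1+a_k(p[k,s])\,r_{k,s}\big).
\]
Under $\Q_k$, the $\zeta_{k,s}$ are martingale differences for the marginal filtration $\mathcal G_s=\F_{p[k,s]}$. Since $\Psi_{p[k,0]}=1$, the density of $\Q_k$ equals $\Psi_p$ on $\Omega_{t-1}$, for every $k$.

Apply Lemma \ref{lem:khin} to $W_{A,k}$ under $\Q_k$, and let $\mathcal E$ be the union of the exceptional events over all $A$ and $k$. Then
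\[
\E\Psi_p\ind_{\Omega_{t-1}\cap\mathcal E}\leq d2^dn^{-3d}.
\]
On $\Omega_{t-1}\setminus\mathcal E$, formulas \eqref{eq:integrated} and \eqref{eq:W} give
\[
\|K_A^t\|_A\lesssim L^4\|K^t_{A\cup\{l\}}\|_{A\cup\{l\}}+Ln^{-1}+L^2\varepsilon X .
\]
We also have $\|K^t_{[d]}\|_{[d]}\leq\|T\|_*\leq\varepsilon^2$ and $n^{-1}\leq\varepsilon^2$. Iterating at most $d-1$ times, we obtain
\[
X\lesssim L^{4d-4}\varepsilon^2+L^{4d-6}\varepsilon X=L^{-4}\varepsilon+L^{-6}X .
\]
Since $n$ is large, $X\leq\varepsilon$. Thus $\Omega_{t-1}\setminus\Omega_t\subset\mathcal E$. As $\Psi_p>0$ on $\Omega_{t-1}$, this proves \eqref{eq:goal}.
\end{proof}

\section{Multiparameter small ball inequality}
We now use Lemma \ref{lem:main} to build a test function. We state the result for arbitrary bounded $f$, because the functions in the applications have Haar coefficients on all layers.

\begin{thm}\label{thm:main}
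Let $d\geq3$ and $n\geq3$. For every real $f\in L_\infty(\Omega)$,
\begin{equation}\label{eq:main}
\Lambda_n(f)\lesssim n^{\frac{d-2}2}(\log n)^{8d}\Big(\|f\|_\infty+\sum_{m>\log^2n}\big(\tfrac54\big)^m\Lambda_{n+m}(f)\Big).
\end{equation}
In particular, for all real coefficients $\alpha_R$,
\[
2^{-n}\sum_{|R|=2^{-n}}|\alpha_R|\lesssim n^{\frac{d-2}2}(\log n)^{8d}\Big\|\sum_{|R|\geq2^{-n}}\alpha_Rh_R\Big\|_\infty .
\]
\end{thm}

\begin{proof}
By \eqref{eq:trivial} we may assume that $n$ is large. Put
\[
f_q=\E_q(fr_q),\qquad\tau=L^{-8d}(n+1)^{-\frac{d-2}2},\qquad T(q)=\tau\ind_{\{|q|=n\}}\sgn f_q .
\]
A flattening of $T$ with $i$ row variables has at most $(n+1)^{d-i-1}$ nonzero entries in each row, and at most $(n+1)^{i-1}$ in each column. By Schur's test, $\|T\|_*\leq L^{-8d}$. Let $\Psi$ and $\Omega'$ be as in Lemma \ref{lem:main}, and put
\[
\Phi=\Psi_{\bar p}\ind_{\Omega'},\qquad\varphi_q=\E_q(\Phi r_q).
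\]
For every path $\Gamma$ from $0$ to $\bar p$, the density \eqref{eq:path} equals $\Phi$ on $\Omega'$. Therefore
\begin{equation}\label{eq:dom}
0\leq\Phi\leq Z_\Gamma,\qquad\|Z_\Gamma-\Phi\|_1\leq n^{-2d}.
\end{equation}
Since $\Phi$ is $\F_{\bar p}$-measurable, $\varphi_q=0$ unless $q\in\{0,\ldots,n\}^d$. In the rest of the proof $q$ ranges over this set. The function $\sum_q\Delta_q\Phi$ arises from $\Phi$ by subtracting the mean in each of the $d$ variables in turn, so its $L_1$ norm is at most $2^d$. Pairing it with $f$ gives
\begin{equation}\label{eq:pair}
\sum_q\E\varphi_qf_q\leq2^d\|f\|_\infty .
\end{equation}

We first identify the coefficients of $\Psi$ up to the layer $n+H$, where $H=L^2$. By Definition \ref{def:gen}, $c_q=0$ for $|q|<n$. For $|q|=n$ we then have $\Psi_q=1$ and $\mu_A(q)=0$ for $\emptyset\neq A\neq[d]$, so $c_q=\tau\sgn f_q$.

Put $\rho=\tau(H+1)^d$ and note that $\rho^2=o(\tau)$. We claim that
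\begin{equation}\label{eq:near}
|c_q|\lesssim\rho^2\quad\text{and hence}\quad|c_q|\leq\tau\qquad(n<|q|\leq n+H).
\end{equation}
Suppose that $|c_{q'}|\leq\tau$ for all $q'\leq q$, $q'\neq q$. At most $(H+1)^d$ points $q'\leq q$ have $|q'|\geq n$. Hence $|\Psi_q-1|\leq\rho$, and $|\mu_A(q)|\leq2\rho$ for $\emptyset\neq A\neq[d]$. Since $\kappa_{[d]}(q)=0$, we get $|\mu_{[d]}(q)|\lesssim\rho^2$, and \eqref{eq:near} follows by induction.

Next we compare $\varphi_q$ with $c_q$ for $|q|\leq n+H$. By the above, $|\Psi_p-1|\leq\rho$ on all of $\Omega$ for every $p\leq q+\mathbf 1$. So the condition $|\kappa_{\{l\}}|\leq\frac14$ holds at every step of a path from $0$ to $q+\mathbf 1$. If $\Gamma$ passes through $q+\mathbf 1$, it follows that $\E_{q+\mathbf 1}Z_\Gamma=\Psi_{q+\mathbf 1}$, and \eqref{eq:dom} yields
\begin{equation}\label{eq:close}
\|\varphi_q-c_q\|_1\leq n^{-2d}\qquad(|q|\leq n+H).
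\end{equation}

For the remaining $q$, let $\Gamma$ pass through $q$. Since $a_l(q')=0$ for $|q'|<n$,
\begin{equation}\label{eq:far}
|\varphi_q|\leq\E_q\Phi\leq\E_qZ_\Gamma\leq\big(\tfrac54\big)^{|q|-n}.
\end{equation}

Inserting \eqref{eq:near}, \eqref{eq:close} and \eqref{eq:far} into \eqref{eq:pair}, and using $|f_q|\leq\|f\|_\infty$, we arrive at
\[
\tau\Lambda_n(f)\lesssim\|f\|_\infty+\rho^2\sum_{n<|q|\leq n+H}\|f_q\|_1+\sum_{m>H}\big(\tfrac54\big)^m\Lambda_{n+m}(f).
\]
By the inequalities of Cauchy--Schwarz and Bessel, the middle term is
\[
\lesssim\rho^2(Hn^{d-1})^{1/2}\|f\|_2\lesssim L^{1-12d}n^{\frac{3-d}2}\|f\|_\infty\leq\|f\|_\infty .
\]
This proves \eqref{eq:main}. For $f=\sum_{|R|\geq2^{-n}}\alpha_Rh_R$ the last sum in \eqref{eq:main} vanishes, which gives the second assertion.
\end{proof}

\begin{cor}
Let $d\geq3$ and let $N$ be large. Every set $\mathcal P\subset\Omega$ of $N$ points satisfies \eqref{eq:disc}.
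\end{cor}

\begin{proof}
We use Roth's computation of the Haar coefficients \cite{roth}. A point of $\mathcal P$ contributes to $\langle D_{\mathcal P},h_R\rangle$ only if it lies in $R$, and then by at most $2^{-d}|R|$ in modulus. The contribution of $Nx_1\cdots x_d$ has modulus $4^{-d}N|R|^2$. Hence $\|\Delta_qD_{\mathcal P}\|_1\leq N2^{-|q|}$ for all $q$.

Choose $n$ with $2N\leq2^n<4N$. If $|q|=n$, at least half of the atoms of $\F_q$ contain no point of $\mathcal P$, so $\|\Delta_qD_{\mathcal P}\|_1\gtrsim1$. Thus $\Lambda_n(D_{\mathcal P})\gtrsim n^{d-1}$. The last sum in \eqref{eq:main} is at most
\[
\sum_{m>\log^2n}\big(\tfrac58\big)^m(n+m+1)^{d-1}=o(1).
\]
Therefore $\|D_{\mathcal P}\|_\infty\gtrsim n^{d/2}(\log n)^{-8d}$.
\end{proof}

The passage from Haar sums to the Brownian sheet goes back to Talagrand \cite{talagrand}. We include a proof adapted to \eqref{eq:main}.

\begin{cor}
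Let $d\geq3$. Then \eqref{eq:sheet} holds for small $\delta$. In view of \eqref{eq:dkll},
\[
-\log\PP(\|\mathbb B\|_\infty\leq\delta)=\delta^{-2}\big(\log\tfrac1\delta\big)^{2d-1-o(1)}\qquad(\delta\to0).
\]
\end{cor}

\begin{proof}
Write $\mathbb B(x)=\mathcal W(\ind_{[0,x)})$, where $\mathcal W$ is white noise on $\Omega$. In this proof $\E$ refers to $\mathcal W$. We have $\langle\mathbb B,h_R\rangle=\mathcal W(\phi_R)$, where $\phi_R$ is the tensor product of the tent functions $\phi_J(y)=\int_y^1h_J$. We use Gaussian concentration \cite{ledoux} in the following form: if $Y=\sum_i|\mathcal W(g_i)|$ has finite mean, then
\[
\PP(|Y-\E Y|\geq t)\leq2e^{-t^2/(2\lambda(Y)^2)},\qquad\lambda(Y)=\sup_\pm\Big\|\sum_i\pm g_i\Big\|_2 .
\]

Let $\psi_J$ be the difference of the tent functions of the two halves of $J$, and let $\psi_R$ denote the tensor products. Each $\psi_J$ is supported on $J$, is $1$-Lipschitz, has mean zero, and satisfies $\|\psi_J\|_2\simeq|J|^{3/2}$. So for $J'\subset J$, the inner product of the normalized functions is $O((|J'|/|J|)^{3/2})$. Their Gram matrix has bounded absolute row sums and is therefore bounded on $\ell_2$, as is its $d$-th tensor power.

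Put $\nu=2^nn^{d-1}$ and
\[
Y_1=\sum_{|R|=2^{d-n}}|\mathcal W(\psi_R)|\leq\Lambda_n(\mathbb B).
\]
The sum has $\simeq\nu$ terms, so $\E Y_1\simeq\nu2^{-3n/2}$ and $\lambda(Y_1)\lesssim\nu^{1/2}2^{-3n/2}$. Hence $\Lambda_n(\mathbb B)\gtrsim n^{d-1}2^{-n/2}$ outside an event of probability $2e^{-c\nu}$.

Let $Y_2$ be the last sum in \eqref{eq:main} for $f=\mathbb B$. Boxes of one shape are disjoint and $|\phi_R|\leq|R|\ind_R$, so
\[
\E\Lambda_k(\mathbb B)\leq(k+1)^{d-1}2^{-k/2},\qquad\lambda(\Lambda_k(\mathbb B))\leq(k+1)^{d-1}2^{-k}.
\]
Since $\frac54<2^{1/2}$, for large $n$ we get $\E Y_2\leq2^{-n/2}$ and $\lambda(Y_2)\leq2^{-n}n^{-d}$. Thus $Y_2\leq2^{1-n/2}$ outside an event of probability $2e^{-\nu}$.

By Theorem \ref{thm:main}, there are $c',c''>0$ such that for large $n$
\[
\PP(\|\mathbb B\|_\infty\leq\delta_n)\leq e^{-c'\nu},\qquad\delta_n=c''2^{-n/2}n^{d/2}L^{-8d}.
\]
Given $\delta$, take the largest $n$ with $\delta_n\geq\delta$. Then $n\simeq\log\frac1\delta$ and $\nu\simeq\delta^{-2}n^{2d-1}L^{-16d}$, which gives \eqref{eq:sheet}.
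\end{proof}

\section{Remarks on the remaining logarithm}
We have not tried to optimize the exponent $8d$. The logarithms have two sources: the triangular truncations in Lemma \ref{lem:calc}(iv), and the demand in Lemma \ref{lem:khin} that all operator norms be small at once.

Better bookkeeping alone is unlikely to remove the second one. Take $d=3$ and $T(q)=\tau\ind_{\{|q|=n\}}$. To first order in $\tau$, the array $\kappa_{\{1,2\}}$ is a Hankel matrix with entries $\tau r_{3,n-i-j}$, and the norm of a random Hankel matrix of this size is of order $\tau(n\log n)^{1/2}$. To reach $\tau\simeq n^{-1/2}$, and with it \eqref{eq:conj}, one would presumably need a version of Lemma \ref{lem:main} that tolerates a small proportion of large singular values. We do not know how to prove one.

\end{document}
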